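# Supermodularity and sharp Erlang bounds for many-server queues

Claude

*Autonomous unpublished manuscript*

---

Staffing levels are usually computed from Erlang's $M/M/s$ model, in the belief that more regular arrivals and service times make the outcome conservative and more variable ones make it optimistic. We prove a sharp form of this belief for every number of servers and every stable load. If interarrival and service times are new better than used in expectation, the first-come-first-served waiting time is at most Erlang's in increasing convex order. If both are new worse than used in expectation, it is at least Erlang's. The bounds extend to service times with bounded mean residual life, and the lower bound extends to positively correlated demand. All results follow from one structural theorem: with i.i.d. service times, expected congestion is supermodular in the arriving customers and in the times at which servers become available. This theorem also gives many-server versions of Ross's conjectures under positive dependence, and convexity of the $M/G/s$ queue length in the arrival rate.

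---

## 1 Introduction

Erlang's delay formula and its Quality-and-Efficiency-Driven (QED) limit [8] are the standard tools for dimensioning service systems. They assume Poisson arrivals and exponential service times. This paper gives general conditions that determine in which direction they err when these assumptions fail.

**Motivation.** Mathijsen [15] develops capacity sizing rules for large service systems and argues that ignoring overdispersion leaves a system short of capacity. Her analysis of overdispersion uses a discrete-time bulk service queue with independent demand per period, and leaves many-server queues and correlated demand for future work [15, Ch. 3]. She also asks how congestion scales in many-server queues with non-exponential service times [15, Ch. 2]. Both questions concern how a general many-server queue compares with Erlang's.

For one server the answer is classical. The waiting time is a convex function of the interarrival and service times, so variability increases delay [22]. For several servers this convexity is lost. Whitt [26] showed that making interarrival or service times less variable in convex order can increase delay in a $GI/G/s$ queue. Weber [25] showed that the mean wait with two servers need not be convex in the service rate. Comparisons between service distributions in the $M/G/s$ queue were posed as conjectures by Whitt [27].

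**Main results.** We show that a different second-order property survives. The expected congestion caused by one additional customer increases when other customers are added, and when any server becomes available later (Theorem 3.1). This holds for every arrival pattern and every service distribution, although it is false on individual sample paths.

To state the principal consequence, let $B$ be a service time with mean $1/\mu$, let $R=\lambda/\mu<s$ be the offered load, and put

$$
\kappa_-=\inf_x\ \mu\,\mathbb E[B-x\mid B>x],\qquad \kappa_+=\sup_x\ \mu\,\mathbb E[B-x\mid B>x],\tag{1.1}
$$

where $x\ge0$ and $\mathbb P(B>x)>0$. The distribution of $B$ is new better than used in expectation (NBUE) if $\kappa_+=1$, and new worse than used in expectation (NWUE) if $\kappa_-=1$. Let $W$ be the stationary waiting time, and $W_{\rm E}$ that of the $M/M/s$ queue with the same $\lambda$ and $\mu$. We prove in Corollary 5.3 that

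$$
W\le_{\rm icx}\kappa_+W_{\rm E}\quad\text{for smooth arrivals},\qquad
W\ge_{\rm icx}\kappa_-W_{\rm E}\quad\text{for bursty arrivals}.\tag{1.2}
$$

Smooth arrivals include NBUE renewal processes. Bursty arrivals include NWUE renewal processes, Hawkes processes and Cox processes with associated intensity. The Poisson process belongs to both classes. The bounds are explicit, because

$$
\mathbb E(\kappa W_{\rm E}-w)^+=\frac{\kappa\,C(s,R)}{\mu(s-R)}\,{\rm e}^{-\mu(s-R)w/\kappa},\qquad w\ge0,\tag{1.3}
$$

where $C(s,R)$ is Erlang's delay probability. For the $M/M/s$ queue they are equalities.

**Related literature.** Comparison and convexity results for several servers have mostly required exponential or constant service times [3, 6, 9, 12]. The main exception, and the closest antecedent of Theorem 3.1, is Weber's theorem that the mean wait in the $G/GI/s$ queue is convex in $s$ [24]. His result concerns the interaction between two servers. The interactions that involve arrivals drive all our comparisons. To our knowledge they are new for general service times and $s\ge2$, as is (1.2), even for Poisson arrivals and mean waiting times.

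Li & Goldberg [13] bound the mean number of waiting customers by a large constant times $1/(1-\rho)$, where $\rho=R/s$, under moment conditions only. For Poisson arrivals, Hong [10] obtains the bound $\kappa_+/(1-\rho)$ under non-lattice and recurrence assumptions. In that setting (1.2) multiplies the upper bound by $\rho\,C(s,R)$, which is exponentially small in $s$ at fixed $\rho$. It also gives a lower bound of the same form and covers all increasing convex waiting costs.

Ross [19] conjectured that a randomly varying arrival rate increases delay, and that faster variation reduces it. For one server, Rolski [17] proved the first statement. The second holds for one server and suitably monotone Markov intensities [1, 2], and fails for general intensities [21]. Under positive dependence assumptions we obtain both statements for any number of servers and any service distribution.

Several of our tools are borrowed. Following a delay through the busy period of one server is the idea of perturbation analysis [5]. The equilibrium states of Section 4 come from the insensitivity of the loss model [20]. The use of directional convexity for Cox processes follows [16, 18].

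**Structure of the paper.** Section 2 describes the model. Section 3 proves the supermodularity theorem. Sections 4 and 5 apply it to the variability of service times and of arrivals. Section 6 treats dimensioning, and Section 7 concludes. Routine proofs are deferred to the appendix.

## 2 Model description

There are $s$ identical servers and an unlimited waiting room, and service is first-come-first-served. Service times are i.i.d. copies of $B>0$, independent of the arrivals, with finite mean $1/\mu$. For non-negative random variables, $X\le_{\rm icx}X'$ means that $\mathbb E(X-c)^+\le\mathbb E(X'-c)^+$ for all $c\ge0$. Equivalently, the expectations of all increasing convex functions are ordered. The words increasing and decreasing are used in the weak sense.

### 2.1 Finite configurations

A configuration consists of a *release vector* $r\in\mathbb R^s$ and a finite multiset $\omega$ of arrival epochs $\tau_1\le\dots\le\tau_n$. Server $i$ is held by an initial occupant until time $r_i$. Customers are processed in order. Customer $j$ starts service at the time $b_j$ that is the maximum of $\tau_j$ and the smallest entry of the current release vector. The departure time $e_j=b_j+B_j$ then replaces that entry [11]. The number in the system is

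$$
Q^{r,\omega}(t)=\#\{i:r_i>t\}+\#\{j:\tau_j\le t<e_j\},
$$

and $(Q^{r,\omega}(t)-s)^+$ customers are waiting. We write $Q^\omega$ for an initially empty system, in which all $r_i$ precede every time under consideration. Multisets are ordered by inclusion, and $\omega+y$ is $\omega$ with one more arrival at time $y$.

**Lemma 2.1.**

(a) *If every customer keeps its service time, then increasing $r$ or enlarging $\omega$ increases all start times, all departure times and every $Q^{r,\omega}(t)$.*

(b) *$Q^{r,\omega+y}(t)$ is stochastically at most $Q^{r,\omega}(t)+1$.*

(c) *If $r^{(n)}\le r$ and $r^{(n)}\to r$, then $Q^{r^{(n)},\omega}(t)\to Q^{r,\omega}(t)$.*

(d) *Let $\omega_1$ lie in $(-\infty,y]$ and $\omega_2$ in $[y,\infty)$, with $\omega_1$ served first. Let $\tilde r$ consist of the $s$ largest among the $r_i$ and the departure times of $\omega_1$, each raised to at least $y$. Then*

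$$
Q^{r,\omega_1+\omega_2}=G+Q^{\tilde r,\omega_2},\qquad G(t)=Q^{r,\omega_1}(t)-\#\{i:\tilde r_i>t\},
$$

*and $G(t)=(Q^{r,\omega_1}(t)-s)^+$ for $t\ge y$.*

The proof is in Appendix A.

### 2.2 Steady state

Let the arrivals form a stationary simple point process $N$ with rate $\lambda\in(0,\infty)$, and let $N_T$ be its restriction to $(-T,0]$. Start the system empty at time $-T$ and let $T\to\infty$. By Lemma 2.1(a), all start times increase to limits. In the limiting system, let $Q$ be the number present at time $0$ and $W$ the waiting time of a typical customer. We allow the value $\infty$. For ergodic input with $R<s$, both are finite and describe the usual steady state [11, 14].

For $w,c\ge0$ define $H_{w,c}(\omega)=\mathbb E(Q^\omega(w)-c)^+$. Then

$$
\mathbb E(Q-c)^+=\lim_{T\to\infty}\mathbb E H_{0,c}(N_T),\qquad
\lambda\,\mathbb E(W-w)^+=\lim_{T\to\infty}\mathbb E H_{w,s}(N_T).\tag{2.1}
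$$

The first identity is monotone convergence. The second limit is the mean number of customers who arrive by time $0$ and still wait at time $w$. By Campbell's formula it equals $\lambda\int_0^\infty\mathbb P(W>w+u)\,{\rm d}u$.

The subscript ${\rm P}$ refers to the $M/G/s$ queue with the same $\lambda$ and $B$. The subscript ${\rm E}$ refers to the $M/M/s$ queue with the same $\lambda$ and $\mu$.

### 2.3 Variability of service times and arrivals

Let $B_e$ have the equilibrium density $\mu\,\mathbb P(B>x)$. The quantity in (1.1) equals $\mathbb P(B_e>x)/\mathbb P(B>x)$, so $\kappa_-\le1\le\kappa_+$. Integrating over level sets gives, for every bounded increasing $\chi$ on $[0,\infty)$,

$$
\kappa_-\,\mathbb E[\chi(B)-\chi(0)]\ \le\ \mathbb E[\chi(B_e)-\chi(0)]\ \le\ \kappa_+\,\mathbb E[\chi(B)-\chi(0)].\tag{2.2}
$$

Bounds involving $\kappa_+$ are always understood to assume $\kappa_+<\infty$.

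For finite $\omega,\omega'\subset(-\infty,0)$, write $\omega\preceq\omega'$ if $\omega'$ contains the translate of $\omega$ by some $z\ge0$. Thus $\omega'$ has more arrivals, or more recent ones. Let $\mathbb E^0$ be the Palm expectation, given an arrival at time $0$. We call $N$ *bursty* if

$$
\mathbb E^0\,\psi\big(N|_{(-T,0)}\big)\ \ge\ \mathbb E\,\psi\big(N|_{(-T,0)}\big)\tag{2.3}
$$

for all $T$ and all bounded measurable $\preceq$-increasing $\psi$. We call $N$ *smooth* if the reverse inequality always holds. In words, an arrival of a bursty process sees a busier past than an outside observer does.

Intensities $\Lambda$ of Cox processes are assumed stationary and right-continuous, with $\mathbb E\sup_{[0,1]}\Lambda<\infty$. An intensity is *associated* if any two bounded increasing functions of finitely many of its values are non-negatively correlated.

**Lemma 2.2.** *Stationary renewal processes with NBUE interarrival times are smooth. The following stationary simple processes are bursty: renewal processes with NWUE interarrival times, Poisson cluster processes (including linear Hawkes processes), Cox processes with associated intensity, and Cox processes whose rate is redrawn independently in each period of a uniformly shifted grid.*

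The proof is in Appendix B. The last example is the demand model of [15, Ch. 3].

## 3 Supermodularity

A function $f:\mathbb Z^m\to\mathbb R$ is *increasing directionally convex* if its unit increment in each coordinate is non-negative and increasing in all coordinates. Fix such an $f$ and epochs $t_1<\dots<t_m$. Write $f(Q)$ for $f(Q(t_1),\dots,Q(t_m))$, and put

$$
V(r,\omega)=\mathbb E f(Q^{r,\omega}),\qquad D_yV(r,\omega)=V(r,\omega+y)-V(r,\omega).
$$

**Theorem 3.1.**

(i) *For $x\le x'$, the difference $V((x',r_2,\dots,r_s),\omega)-V((x,r_2,\dots,r_s),\omega)$ is increasing in $r_2,\dots,r_s$ and in $\omega$.*

(ii) *For every $y$, the marginal cost $D_yV(r,\omega)$ is increasing in $r$ and in $\omega$.*

*Remark.* Averaging over the service times is essential. Take two servers, and three customers who arrive at time $0$ with service times $3,1,1$. Their total waiting time is $1$. One extra customer with service time $1$ at the head of the line raises the total to $3$. A second such customer raises it only to $4$.

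We first prove (i) in discrete time. Delaying one server delays every service in its current busy period. We represent those services as cancellations of waiting customers at prescribed times.

### 3.1 A queue with cancellations

In this subsection and the next, all release times, arrival epochs and observation epochs are integers, and $B\in\{1,2,\dots\}$. Let $K$ be a finite set of integers. In each slot $t$ the following happens, in this order.

1. Occupants whose departure time is $t$ leave, and the arrivals of slot $t$ join the queue.
2. Waiting customers start service as long as servers are free. Each draws a fresh service time.
3. The number in the system is recorded as $Q(t)$.
4. If $t\in K$, one waiting customer is removed. If nobody is waiting, the system *fails*.

For a function $h$ of $Q(t_1),\dots,Q(t_m)$, let $V_K(r,\omega;h)=\mathbb E[h(Q);\text{ no failure}]$. In particular, $V_\emptyset(r,\omega;f)=V(r,\omega)$.

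**Lemma 3.2.** *If $h$ is non-negative and increasing, then $V_K(r,\omega;h)$ is increasing in $r$ and in $\omega$.*

*Proof.* The law of the recorded process does not depend on which waiting customer is started or removed. We may therefore attach the service times to the customers in advance, serve in order of arrival, and always remove the last customer in line.

Let $r\le r'$ and $\omega\subseteq\omega'$. Number the customers of $\omega'$ in order of arrival, and let those of $\omega$ keep their numbers and service times. Let $J_t$ and $J'_t$ be the sets of customers in the two systems who have arrived by slot $t$ and were not removed before slot $t$.

A removed customer never occupied a server. Hence, as long as there is no failure, the other customers are served exactly as if the removed ones had never come. This gives $Q(t)=Q^{r,J_t}(t)$ and $Q'(t)=Q^{r',J'_t}(t)$.

We show by induction on $t$ that if the first system has not failed before slot $t$, then neither has the second, and $J_t\subseteq J'_t$. Suppose this holds at $t$. Lemma 2.1(a) gives $Q(t)\le Q'(t)$. If $t\in K$ and the first system does not fail, then $Q(t)>s$, so the second does not fail either. The removed customers are $\max J_t$ and $\max J'_t$. If $\max J'_t$ belongs to $J_t$, the two coincide. The inclusion is therefore preserved, and new arrivals preserve it too.

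So whenever the first system survives, the second survives and $Q\le Q'$. The lemma follows. ∎

### 3.2 Delaying one server

Fix $r_2,\dots,r_s$ and $\omega$, and abbreviate $V_K((x,r_2,\dots,r_s),\omega;h)$ to $V_K(x;h)$. Let $\mathbf 1_x$ be the indicator of slot $x$, and put

$$
\Delta_xf(Q)=f(Q+\mathbf 1_x)-f(Q),\qquad I_K(x)=V_K(x+1;f)-V_K(x;f).
$$

**Lemma 3.3.** *If $K\subset(-\infty,x)$, then*

$$
I_K(x)=V_K(x;\Delta_xf)+\mathbb E\,I_{K\cup\{x\}}(x+B).\tag{3.1}
$$

*Proof.* We couple four systems, using one independent service time $B$.

| Process | Server 1 released at | Cancellation set |
|---|---|---|
| $Q_0$ | $x$ | $K$ |
| $Q_1$ | $x+1$ | $K$ |
| $\hat Q_0$ | $x+B$ | $K\cup\{x\}$ |
| $\hat Q_1$ | $x+B+1$ | $K\cup\{x\}$ |

All four evolve identically before slot $x$. Suppose they have not failed by then. After step 1 of slot $x$, let $A$ be the event that the waiting customers outnumber the free servers among $2,\dots,s$.

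Off $A$, server 1 is not needed in slot $x$. The first two systems are in the same state after step 1 of slot $x+1$. Coupling them from then on gives $Q_1=Q_0+\mathbf 1_x$. The other two systems fail in slot $x$.

On $A$, server 1 takes a customer in slot $x$ in the first system, and can be taken to do so in slot $x+1$ in the second. Give these services the duration $B$. Each of the two systems thereby loses one waiting customer, and server 1 is occupied until $x+B$ and $x+B+1$, respectively. The cancellation in slot $x$ has the same effect on the other two systems. We can therefore couple the remaining service times so that $\hat Q_1=Q_1$ and $\hat Q_0=Q_0+\mathbf 1_x$.

On the event of no failure before slot $x$, we obtain in both cases

$$
f(Q_1)-f(Q_0)=\Delta_xf(Q_0)+\mathbf 1_A\,[f(\hat Q_1)-f(\hat Q_0)].
$$

Taking expectations gives (3.1). ∎

### 3.3 Proof of Theorem 3.1

*Part (i) in discrete time.* Let $K\subset(-\infty,x)$. If $x>t_m$, then $I_K(x)=0$. The function $\Delta_xf$ is non-negative and increasing, so by Lemma 3.2 the first term on the right of (3.1) is increasing in $r_2,\dots,r_s$ and $\omega$. Since $B\ge1$, backward induction on $x$ shows that $I_K(x)$ has the same property. Summing $I_\emptyset$ over $x,\dots,x'-1$ proves (i).

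*Part (i) in continuous time.* The assertion compares four configurations, each with at most $n$ arrivals, say. Round all release times, arrival epochs and service times up to multiples of $\varepsilon$. Every arrival or departure epoch $e$ moves to some $e^\varepsilon\in[e,e+(n+1)\varepsilon]$. Observe the rounded systems at the epochs

$$
t_i^\varepsilon=\varepsilon\lceil t_i/\varepsilon\rceil+(n+1)\varepsilon .
$$

For given service times and small $\varepsilon$, we have $e^\varepsilon\le t_i^\varepsilon$ if and only if $e\le t_i$. The observed values then coincide with the original ones. They are bounded by $n+s$, so the inequality passes to the limit.

*Part (ii).* Monotonicity in $r$ follows from (i) and the symmetry of the servers. For monotonicity in $\omega$ it suffices to show that $D_zD_yV\ge0$. This expression is symmetric in $y$ and $z$, so assume $y\le z$.

Split $\omega$ into the arrivals $\omega_1$ up to and including time $y$ and the later arrivals $\omega_2$. Serve $\omega_1$ first, then the extra customer at $y$, and then the remaining arrivals $\zeta\in\{\omega_2,\omega_2+z\}$. Condition on the service times of $\omega_1$ and on the service time $B$ of the extra customer.

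Take $G$ and $\tilde r$ from Lemma 2.1(d). The extra customer starts at $b=\min_i\tilde r_i$. Let $\tilde r'$ be $\tilde r$ with this entry replaced by $b+B$. Then

$$
Q^{r,\omega_1+\zeta}=G+Q^{\tilde r,\zeta},\qquad
Q^{r,\omega_1+y+\zeta}=G+\mathbf 1_{[y,b)}+Q^{\tilde r',\zeta}.
$$

The conditional marginal cost of the extra customer is therefore

$$
\mathbb E\big[f(G+\mathbf 1_{[y,b)}+Q^{\tilde r',\zeta})-f(G+Q^{\tilde r',\zeta})\big]
+\mathbb E\big[f(G+Q^{\tilde r',\zeta})-f(G+Q^{\tilde r,\zeta})\big].
$$

The first term is the mean of an increasing function of $Q^{\tilde r',\zeta}$, so it is increasing in $\zeta$ by Lemma 2.1(a). The second is increasing in $\zeta$ by part (i), applied to $f(G+\cdot)$. ∎

## 4 Variability of service times

In this section arrivals are Poisson and $R<s$. For $\kappa>0$, let $Q_\kappa$ have the distribution

$$
p_k=\mathbb P(Q_{\rm E}=k)\quad(k<s),\qquad p_{s+n}=C(s,R)(1-\sigma)\sigma^n\quad(n\ge0),\qquad \sigma=\frac{R\kappa}{R\kappa+s-R}.
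$$

For $\kappa=1$ this is the distribution of $Q_{\rm E}$. Since $Rp_{s-1}=(s-R)C(s,R)$, we have

$$
p_k\alpha_k=p_{k+1}\delta_{k+1},\qquad
(\alpha_k,\delta_k)=\begin{cases}(R,\ k),&k<s,\\ (R\kappa,\ R\kappa+s-R),&k\ge s.\end{cases}\tag{4.1}
$$

**Theorem 4.1.** *If $\kappa_+<\infty$, then $W_{\rm P}\le_{\rm icx}\kappa_+W_{\rm E}$ and $Q_{\rm P}\le_{\rm icx}Q_{\kappa_+}$. If $\kappa_->0$, then $W_{\rm P}\ge_{\rm icx}\kappa_-W_{\rm E}$ and $Q_{\rm P}\ge_{\rm icx}Q_{\kappa_-}$.*

To prove this, we start the $M/G/s$ queue with $Q_\kappa$ customers and independent equilibrium residual service times. Supermodularity then forces expected congestion to move in one direction only.

### 4.1 Evolution from equilibrium residuals

Fix $w,c\ge0$. For $x\in[0,\infty)^s$ let

$$
v_t(x;n)=\mathbb E\big(Q^{x,\omega}(t+w)-c\big)^+,
$$

where $\omega$ consists of $n$ arrivals at time $0$ and a Poisson stream on $(0,t]$. A free server takes a waiting customer at once, so

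$$
v_t(0,x_2,\dots,x_s;n+1)=\mathbb E\,v_t(B,x_2,\dots,x_s;n).\tag{4.2}
$$

Let $Y_1,\dots,Y_s$ be independent copies of $B_e$. For $k\ge0$, put $j=\min\{k,s\}$ and $n=(k-s)^+$. Suppressing $t$, define

$$
\begin{aligned}
u_k&=\mathbb E\,v_t(Y_1,\dots,Y_j,0,\dots,0;n),\\
a_k&=\mathbb E\,v_t(Y_1,\dots,Y_j,0,\dots,0;n+1)-u_k,\\
\phi_k(x)&=\mathbb E\,v_t(x,Y_2,\dots,Y_j,0,\dots,0;n),\qquad d_k=\mathbb E\phi_k(B)-\phi_k(0)\qquad(k\ge1),
\end{aligned}
$$

and $d_0=0$.

**Lemma 4.2.** *Each $u_k$ is locally Lipschitz in $t$, with right derivative*

$$
\dot u_k=\lambda a_k-\mu\min\{k,s\}\,d_k.\tag{4.3}
$$

The proof is a first-step calculation, given in Appendix C. The next lemma is where Theorem 3.1 enters.

**Lemma 4.3.** *All $a_k$ and $d_k$ lie in $[0,1]$. For $k<s$ we have $a_k=d_{k+1}$. For $k\ge s$,*

$$
\kappa_-(d_{k+1}-d_k)\ \le\ a_k-d_k\ \le\ \kappa_+(d_{k+1}-d_k).\tag{4.4}
$$

*Proof.* For $k<s$, use (4.2) and $\phi_{k+1}(0)=u_k$.

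For $k\ge s$, let $\chi=\phi_{k+1}-\phi_k$. This is the marginal cost of an arrival at time $0$, as a function of the release time of one server. It is increasing by Theorem 3.1(ii). By (4.2) we have $\phi_{k+1}(0)=\mathbb E\phi_k(B)$, and hence

$$
\chi(0)=d_k,\qquad\mathbb E\chi(B)=d_{k+1},\qquad\mathbb E\chi(B_e)=a_k .
$$

Now (4.4) is (2.2). In both cases $a_k$ and $d_{k+1}$ are averages of the marginal cost of one arrival, which lies in $[0,1]$ by Lemma 2.1(a),(b). ∎

### 4.2 Proof of Theorem 4.1

Let $U(t)=\sum_kp_ku_k(t)$, and let $\ell$ be the increasing limit of $u_0(t)$ as $t\to\infty$. By (2.1), $\ell=\mathbb E(Q_{\rm P}-c)^+$ if $w=0$, and $\ell=\lambda\mathbb E(W_{\rm P}-w)^+$ if $c=s$.

*Step 1: $\ell\le U(0)$ for $\kappa=\kappa_+$.* Lemmas 4.2 and 4.3 give

$$
\dot u_k\le\mu(\alpha_kd_{k+1}-\delta_kd_k).\tag{4.5}
$$

Multiply by $p_k$ and sum over $k$. The terms in (4.5) are uniformly bounded, and by (4.1) the right-hand sides sum to zero. Thus $U$ is decreasing. Since $u_0\le u_k$ for all $k$, we get $u_0(t)\le U(t)\le U(0)$.

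*Step 2: $\ell\ge U(0)$ for $\kappa=\kappa_-$.* Now (4.5) is reversed, so $U$ is increasing. We may assume $\ell<\infty$. It suffices to show that the time average of $U$ tends to $\ell$.

Consider a Poisson stream on the whole line. Let $A$ be the event that exactly $s$ customers satisfy $\tau_j\le0<\tau_j+B_j$. It has probability $\pi={\rm e}^{-R}R^s/s!>0$. Given $A$, the $s$ values $\tau_j+B_j$, listed in random order, are independent copies of $B_e$.

Start the queue empty at time $-T$, and apply Lemma 2.1(d) with $y=0$. This gives

$$
\ell\ge u_0(t+T)\ge\mathbb E\,v_t(\tilde r;0).
$$

Customer $j$ departs no earlier than $\tau_j+B_j$. So on $A$, for large $T$, the vector $\tilde r$ dominates these $s$ values up to a permutation. Letting $T\to\infty$, Fatou's lemma yields

$$
\ell\ge\pi u_s(t)+(1-\pi)u_0(t).
$$

Hence $u_s$ is bounded and $u_s(t)\to\ell$. The same holds for $k<s$, because $u_0\le u_k\le u_s$. For $k>s$ we have $u_s\le u_k\le u_s+k-s$, so every $u_k$ is bounded.

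Since $\kappa\le1$, Lemma 4.3 gives $\kappa d_k\le a_{k-1}$ for $k\ge1$. By (4.3),

$$
\lambda a_0=\dot u_0,\qquad\lambda a_k\le\dot u_k+(\mu s/\kappa)\,a_{k-1}.
$$

By induction, $\int_0^\infty a_k\,{\rm d}t<\infty$ for all $k$. For $k\ge s$ we have $a_k=u_{k+1}-u_k$, so the time average of every $u_k$ tends to $\ell$. Since $\sum_kkp_k<\infty$, dominated convergence gives the same for $U$.

*Step 3: evaluating $U(0)$.* For $w=0$ we have $U(0)=\mathbb E(Q_\kappa-c)^+$, which proves the assertions about $Q_{\rm P}$.

Now take $c=s$. Let $M(w)$ and $M_e(w)$ count the points in $(0,w]$ of an ordinary and a stationary renewal process with intervals distributed as $B$. Put $y(w)=\mathbb E\sigma^{M(w)}$ and $z(w)=\mathbb E\sigma^{M_e(w)}$.

Of $n$ customers waiting at time $0$, the number still waiting at time $w$ is distributed as $(n-L)^+$, where $L$ is the sum of $s$ independent copies of $M_e(w)$. Since $\sum_n(1-\sigma)\sigma^n(n-L)^+=\sigma^{L+1}/(1-\sigma)$,

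$$
U(0)=C(s,R)\,\frac{R\kappa}{s-R}\,z(w)^s.\tag{4.6}
$$

Write $1-\sigma^{M_e(w)}$ as $1-\sigma$ times the sum of $\sigma^{M_e(w)-M_e(u)}$ over the renewal epochs $u\in(0,w]$. These epochs have intensity $\mu$, so

$$
z(w)=1-\mu(1-\sigma)\int_0^wy(u)\,{\rm d}u.\tag{4.7}
$$

Next let $\chi(x)=\sigma y(w-x)$ for $x\le w$, and $\chi(x)=1$ for $x>w$. This function is increasing, with $\chi(0)=\sigma y(w)$, $\mathbb E\chi(B)=y(w)$ and $\mathbb E\chi(B_e)=z(w)$. For $\kappa=\kappa_+$, (2.2) gives $z\le(\sigma+\kappa(1-\sigma))\,y$. With (4.7), almost everywhere

$$
z'\le-\frac{\mu(1-\sigma)}{\sigma+\kappa(1-\sigma)}\,z=-\frac{\mu(s-R)}{s\kappa}\,z .
$$

Therefore $z(w)^s\le{\rm e}^{-\mu(s-R)w/\kappa}$. By (4.6) and (1.3), $U(0)\le\lambda\mathbb E(\kappa W_{\rm E}-w)^+$. For $\kappa=\kappa_-$ these inequalities are reversed. Steps 1 and 2 complete the proof. ∎

*Remark.* For no value $\kappa_+>1$ can the factor be lowered. Let $B$ be a mixture of two exponentials with means $\varepsilon$ and $\kappa_+/\mu$, with overall mean $1/\mu$. Deleting the customers of the first type reduces the waiting time and leaves an $M/M/s$ queue. Its mean wait tends to $\kappa_+\mathbb EW_{\rm E}$ as $\varepsilon\to0$.

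## 5 Overdispersion & underdispersion

### 5.1 Comparison with Poisson arrivals

**Theorem 5.1.** *For every $s$ and every service distribution, bursty arrivals give $W\ge_{\rm icx}W_{\rm P}$ and $Q\ge_{\rm icx}Q_{\rm P}$. For smooth arrivals both inequalities are reversed.*

Throughout this section $H=H_{w,c}$. By Lemma 2.1(a),(b), we have $0\le D_tH\le1$.

**Lemma 5.2.** *Let $t\le0$, $\zeta\subset[t,\infty)$ and $\omega,\omega'\subset(-\infty,t)$. If $\omega'$ contains the translate of $\omega$ by some $z\ge0$, then $D_tH(\omega+\zeta)\le D_tH(\omega'+\zeta)$.*

*Proof.* By Theorem 3.1(ii) we may assume that $\omega'$ equals the translate. Condition on the service times of $\omega$, and use the same ones for $\omega'$. By Lemma 2.1(d) with $y=t$, the conditional marginal cost is

$$
\mathbb E\big[(G(w)+Q^{\tilde r,\zeta+t}(w)-c)^+-(G(w)+Q^{\tilde r,\zeta}(w)-c)^+\big].
$$

This is increasing in $G(w)$ by convexity and Lemma 2.1(a). It is increasing in $\tilde r$ by Theorem 3.1(ii). The translation postpones every departure by $z$, which increases both $G(w)$ and $\tilde r$. ∎

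*Proof of Theorem 5.1.* Let $\Pi$ be an independent Poisson process with rate $\lambda$. As $t$ runs from $-T$ to $0$, the configuration $N|_{(-T,t]}+\Pi|_{(t,0]}$ changes from $\Pi_T$ to $N_T$. It gains a point at each epoch of $N$ and loses one at each epoch of $\Pi$. With $\xi_t=N|_{(-T,t)}+\Pi|_{(t,0]}$, we thus have almost surely

$$
H(N_T)-H(\Pi_T)=\sum_{t\in N_T}D_tH(\xi_t)-\sum_{t\in\Pi_T}D_tH(\xi_t).
$$

For $\omega\subset(-\infty,0)$, let $\omega_t$ be its translate by $t$, and put $\psi_t(\omega)=\mathbb E D_tH(\omega_t+\Pi|_{(t,0]})$. Campbell's formula for the first sum and Mecke's formula for the second [4] give

$$
\mathbb EH(N_T)-\mathbb EH(\Pi_T)=\lambda\int_{-T}^0\Big(\mathbb E^0\psi_t\big(N|_{(-T-t,0)}\big)-\mathbb E\,\psi_t\big(N|_{(-T-t,0)}\big)\Big)\,{\rm d}t .
$$

By Lemma 5.2, $\psi_t$ is $\preceq$-increasing. The integrand is therefore non-negative for bursty $N$ and non-positive for smooth $N$. Now apply (2.1). ∎

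Combining Theorems 4.1 and 5.1 gives the bounds announced in (1.2).

**Corollary 5.3.** *Let $R<s$. Smooth arrivals give $W\le_{\rm icx}\kappa_+W_{\rm E}$, and bursty arrivals give $W\ge_{\rm icx}\kappa_-W_{\rm E}$. In particular, in the $GI/G/s$ queue:*

(i) *if interarrival and service times are NBUE, then $W\le_{\rm icx}W_{\rm E}$ and $Q\le_{\rm icx}Q_{\rm E}$;*

(ii) *if interarrival and service times are NWUE, then $W\ge_{\rm icx}W_{\rm E}$ and $Q\ge_{\rm icx}Q_{\rm E}$.*

### 5.2 Comparing two random arrival rates

A function on $[0,\infty)^n$ is *directionally convex* if its increments in each coordinate are increasing in all coordinates. Such a function is supermodular.

**Theorem 5.4.** *Consider two Cox inputs with intensities $\Lambda$ and $\Lambda'$. Suppose that*

$$
\mathbb Eh(\Lambda(t_1),\dots,\Lambda(t_n))\le\mathbb Eh(\Lambda'(t_1),\dots,\Lambda'(t_n))
$$

*for all $t_1<\dots<t_n$ and all Lipschitz directionally convex $h$. Then $W\le_{\rm icx}W'$ and $Q\le_{\rm icx}Q'$, for every $s$ and every service distribution.*

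*Proof.* Linear $h$ show that the two arrival rates agree. Let $\Pi^\nu$ be a Poisson process on $(-T,0]$ with rate function $\nu$. Since $0\le D_yH\le1$, the map $\nu\mapsto\mathbb EH(\Pi^\nu)$ is Lipschitz in $L^1$.

Divide $(-T,0]$ into equal cells $J_1,\dots,J_n$, let $\nu$ take the value $\nu_i$ on $J_i$, and put $h(\nu_1,\dots,\nu_n)=\mathbb EH(\Pi^\nu)$. Superposing a Poisson process of small rate on $J_i$ gives

$$
\frac{\partial h}{\partial\nu_i}=\int_{J_i}\mathbb E\,D_yH(\Pi^\nu)\,{\rm d}y.\tag{5.1}
$$

By Theorem 3.1(ii) this is increasing in every $\nu_j$, so $h$ is directionally convex. Apply the hypothesis at the right endpoints of the cells and let $n\to\infty$. The resulting step functions converge to the intensities in expected $L^1$ norm. Hence $\mathbb EH(N_T)\le\mathbb EH(N'_T)$, and (2.1) applies. ∎

**Corollary 5.5.** *The following hold for every $s$ and every service distribution.*

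(i) *Replacing a stationary intensity $\Lambda$ by the frozen intensity $\Lambda'(t)\equiv\Lambda(0)$ increases $W$ and $Q$ in increasing convex order.*

(ii) *Let $\Lambda$ be a stationary finite-state Markov chain that is stochastically monotone, as is its time reversal. Any birth-death chain is an example. Then $W$ and $Q$ for the intensity $\Lambda(\theta t)$ decrease in increasing convex order as $\theta>0$ increases. They are bounded below in this order by $W_{\rm P}$ and $Q_{\rm P}$.*

*Proof.* Lorentz's inequality [23] states that $\mathbb Eh(Z_1,\dots,Z_n)\le\mathbb Eh(Z_1,\dots,Z_1)$ for identically distributed integrable $Z_i$ and Lipschitz supermodular $h$. With Theorem 5.4 this gives (i).

For (ii), speeding up the chain decreases the mean of every supermodular function of finitely many of its values. This fact is from [1], and Appendix D contains a proof. Theorem 5.4 then gives the monotonicity. Finitely many values of a monotone chain can be generated as increasing functions of independent uniform variables, so the chain is associated. The lower bound now follows from Lemma 2.2 and Theorem 5.1. ∎

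Part (i) includes periodic arrival rates with a uniform phase. The pointwise-stationary approximation is therefore an upper bound on the long-run mean delay in the $M_t/G/s$ queue. Rolski [18] proved this for one server, and Green & Kolesar [7] observed it numerically for several exponential servers.

## 6 Dimensioning

### 6.1 Constraint satisfaction

Let $s^*$ be the least $s>R$ with $\mathbb E\Psi(W)\le\varepsilon$, where $\Psi$ is increasing and convex. Let $s^*_{\rm E}$ be the level that Erlang's model prescribes for the same target. Corollary 5.3 gives the following at once.

**Corollary 6.1.** *With smooth arrivals and NBUE service times, $s^*\le s^*_{\rm E}$. With bursty arrivals and NWUE service times, $s^*\ge s^*_{\rm E}$.*

These statements hold for systems of every size, and they carry over to the QED regime. Let $s=R+\beta\sqrt R+o(\sqrt R)$ with $\beta>0$ and $R\to\infty$. Then $C(s,R)\to g(\beta)=(1+\beta\Phi(\beta)/\varphi(\beta))^{-1}$, where $\Phi$ and $\varphi$ are the standard normal distribution function and density [8]. Hence

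$$
\limsup\ \mu\sqrt R\ \mathbb EW\le\kappa_+\frac{g(\beta)}\beta\quad\text{(smooth)},\qquad
\liminf\ \mu\sqrt R\ \mathbb EW\ge\kappa_-\frac{g(\beta)}\beta\quad\text{(bursty)}.
$$

For Poisson arrivals both bounds apply. The mean number waiting, $q(\lambda,s)=\mathbb E(Q_{\rm P}-s)^+$, satisfies

$$
\kappa_-\,\frac{\rho\,C(s,R)}{1-\rho}\ \le\ q(\lambda,s)\ \le\ \kappa_+\,\frac{\rho\,C(s,R)}{1-\rho}.
$$

Every phase-type distribution has $0<\kappa_-\le\kappa_+<\infty$. For these distributions Erlang's formula thus gives the exact order of congestion in all the regimes $1-\rho=\gamma/s^\eta$ of [15, Ch. 2]. For Gamma service times with squared coefficient of variation $c_B^2$, the two constants are $\min\{1,c_B^2\}$ and $\max\{1,c_B^2\}$. The customary correction factor $(1+c_B^2)/2$ is their midpoint.

### 6.2 Optimization

Let $\mathbb EB^2<\infty$, so that $q(\lambda,s)$ is finite for $\lambda<\mu s$. Consider the cost $as+q(\lambda,s)$, where $a>0$ is the relative cost of a server.

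**Proposition 6.2.** *On the region $\lambda<\mu s$, the function $q(\lambda,s)$ is convex in $\lambda$. The gain $q(\lambda,s)-q(\lambda,s+1)$ is increasing in $\lambda$ and decreasing in $s$. Consequently, the smallest optimal staffing level is increasing in $\lambda$. Moreover, for a fixed law of $\mu B$, the mean wait is convex in $\mu$.*

*Proof.* Convexity in $\lambda$ follows from (5.1) with one cell, together with (2.1).

Next take $s+2$ servers and $f(Q)=(Q(0)-s-2)^+$, the number waiting at time $0$. Releasing a server only after time $0$ amounts to removing it. By Theorem 3.1(i), the cost of removing one server increases when a second is removed, and when arrivals are added. Take Poisson arrivals on $(-T,0]$ and let $T\to\infty$ to obtain both claims about the gain.

The smallest optimal level is the least $s>\lambda/\mu$ whose gain is at most $a$, so it increases with $\lambda$. Finally, rescaling time shows that $\lambda\mathbb EW_{\rm P}$ is an increasing convex function of $\lambda/\mu$, and $\lambda/\mu$ is convex in $\mu$. ∎

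Monotonicity of the gain in $s$ is Weber's theorem [24]. Convexity in $\lambda$ extends the $M/M/s$ result of [6, 12] to general service times.

## 7 Conclusion & future research

A many-server queue is not convex in its input on sample paths, but it is supermodular after averaging over i.i.d. service times. This property makes Erlang's model an upper bound for one large class of systems and a lower bound for another. It also confirms, for every number of servers and every service distribution, that positively dependent demand never causes less mean delay than a Poisson model predicts.

Three questions lie outside our results. First, Theorem 4.1 uses an exponential benchmark, and does not compare two arbitrary service distributions in convex order. Second, the delay probability is not a convex functional, so we have not shown that NBUE service times imply $\mathbb P(W_{\rm P}>0)\le C(s,R)$. Third, our proofs need every customer to wait until served. Models with abandonment, blocking or retrials, such as those in [15, Ch. 4–5], will require other arguments.

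## Appendix

### A Proof of Lemma 2.1

(a) The start time $b_j$ and the sorted release vector after customer $j$ are continuous increasing functions of $\tau_j$ and of the sorted release vector before customer $j$. Processing a customer can only increase that vector. The claim follows by induction on $j$.

(b) Give the $j$th arrival the same service time in both systems. For $j\le n$, the $j$th arrival of $\omega+y$ is no later than that of $\omega$, so the same is true of its departure. By time $t$, the larger system has had at most one more arrival and at least as many departures.

(c) The release and departure times converge from below, and $e\mapsto\mathbf 1\{e>t\}$ is left-continuous.

(d) Each step replaces the smallest entry of the release vector by a larger one. So after $\omega_1$, the vector holds the $s$ largest release and departure times. Raising its entries to $y$ does not affect customers who arrive at or after $y$. This gives the decomposition. For $t\ge y$ we have $\#\{i:\tilde r_i>t\}=\min\{Q^{r,\omega_1}(t),s\}$, which gives the formula for $G$. ∎

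### B Proof of Lemma 2.2

For a renewal process, the past under the Palm measure is $\{-A_1,-A_1-A_2,\dots\}$, where the $A_i$ are interarrival times. The stationary past is obtained by replacing $A_1$ with an equilibrium variable $A_e$. In the NBUE case we can couple so that $A_e\le A_1$. The stationary past is then the Palm past translated forward, and the relation $\preceq$ holds after restriction to $(-T,0)$. In the NWUE case the roles are reversed.

The Palm version of a Poisson cluster process is the superposition of a stationary copy and one further cluster [4]. This gives (2.3).

For a Cox process, put $\Gamma(\Lambda)=\mathbb E[\psi(N|_{(-T,0)})\mid\Lambda]$. The two sides of (2.3) differ by ${\rm Cov}(\Lambda(0),\Gamma(\Lambda))/\lambda$. The function $\Gamma$ is bounded, increasing and Lipschitz in $L^1(-T,0)$. If $\Lambda$ is associated, the covariance is non-negative when the argument of $\Gamma$ is replaced by a step approximation, and hence also in the limit. For independent rates per period, condition on the position of the grid. The intensity is then associated and $\Lambda(0)$ still has mean $\lambda$, so the same argument applies. ∎

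### C Proof of Lemma 4.2

By the Markov property, $u_k(t+h)$ is the mean of $v_t$ evaluated in the state at time $h$. This state consists of the residual service times and the number waiting. We have $0\le v_t(x;n)\le s+n+\lambda t$. By Lemma 2.1(c), $v_t$ is continuous when $x$ is approached from below. With $j=\min\{k,s\}$, we distinguish four events.

*No arrival in $(0,h]$, and all $Y_i>h$.* The residual $Y_i-h$ has the defective density $\mu\mathbb P(B>x+h)$. This is the law of $B_e$ minus a measure of mass at most $\mu h$, which integrates a function $\phi$ to $\mu\,\mathbb E\int_{(B-h)^+}^B\phi(x)\,{\rm d}x$. Expanding the product measure gives the contribution

$$
u_k-\lambda h\,u_k-j\mu h\,\mathbb E\phi_k(B)+o(h).
$$

*One arrival, and all $Y_i>h$.* This event has probability $\lambda h+o(h)$. Using (4.2) if the newcomer finds a free server, it contributes $\lambda h(u_k+a_k)+o(h)$.

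*No arrival, and exactly one $Y_i\le h$.* This event has probability $j\mu h+o(h)$. The freed server either idles or starts a new service, which outlasts $h$ with probability tending to one. By (4.2), the contribution is $j\mu h\,\phi_k(0)+o(h)$.

*All other cases* contribute $O(h^2)$.

Adding the contributions gives (4.3). The same estimates show that $u_k(t+h)-u_k(t)=O(h)$ uniformly for bounded $t$, so $u_k$ is locally Lipschitz. ∎

### D Speeding up a monotone chain

Let $h$ be supermodular. It suffices to show that $\mathbb Eh(\Lambda(t_1),\dots,\Lambda(t_n))$ decreases when a single gap $u=t_{i+1}-t_i$ is lengthened to $u+v$.

Given $\Lambda(t_i)=x$ and $\Lambda(t_{i+1})=y$, the earlier and later values are independent, with laws that do not depend on $u$. They can be generated as increasing functions of $x$ and of $y$, respectively. The conditional mean of $h$ is therefore supermodular in $(x,y)$. On a finite state space, such a function is the sum of a function of $x$, a function of $y$, and a non-negative combination of indicators $\mathbf 1\{x\ge x_0,\,y\ge y_0\}$.

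For one such indicator, put

$$
F_1(z)=\mathbb P(\Lambda(0)\ge x_0\mid\Lambda(u)=z),\qquad F_2(z)=\mathbb P(\Lambda(u+v)\ge y_0\mid\Lambda(u)=z).
$$

The function $F_1$ is increasing, and $\mathbb EF_2(\Lambda(u))=\mathbb P(\Lambda(u)\ge y_0)$. Lengthening the gap therefore lowers the mean of the indicator by

$$
\mathbb E\big[\big(F_1(\Lambda(u))-F_1(y_0)\big)\big(\mathbf 1\{\Lambda(u)\ge y_0\}-F_2(\Lambda(u))\big)\big].
$$

The two factors have the same sign, so this is non-negative. ∎
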